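\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{com}{Comment}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Breaking undular bores for the Camassa--Holm equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the long-time asymptotics of dissipative solutions of the Camassa--Holm equation whose initial datum steps down from a level $a>0$ to a level $b<0$. The momentum changes sign, the solution keeps breaking, and the flow is not isospectral. A front forms, and we compute its speed and the rate at which energy is lost. For $1/3\le a/|b|\le3$ these are the values for the classical shock. Outside this range the solution becomes a breaking undular bore. A cusped front, faster and less dissipative than the classical shock, leads a periodic train of peakons, which is continued by an expanding modulated elliptic wave. The asymptotics holds in the mean, for smooth step-like data of any size and without spectral assumptions. The proof rests on an inequality for time averages of Weyl functions along characteristics.

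\medskip\noindent\emph{Keywords:} Camassa--Holm equation, step-like initial data, wave breaking, dispersive shock wave, Weyl function.
\end{abstract}

\section{Introduction}

This paper concerns the Camassa--Holm (CH) equation
\begin{equation}\label{CH0}
u_t-u_{txx}+2\omega u_x+3uu_x=2u_xu_{xx}+uu_{xxx},\qquad x\in\R,\ t>0,
\end{equation}
with an initial datum that tends to $c_l$ at $-\infty$ and to $c_r$ at $+\infty$. Passing from $u$ to $u(x-\omega t,t)+\omega$ removes $\omega$ and turns the limits into $a=c_l+\omega$ and $b=c_r+\omega$. The problem then reads
\begin{equation}\label{CH}
u_t+uu_x+P_x=0,\qquad P=\tfrac12\exp(-|x|)*\bigl(u^2+\tfrac12u_x^2\bigr),\qquad u(x,0)=u_0(x).
\end{equation}
We write $m=u-u_{xx}$ for the momentum, and we treat the case $a>0>b$.

Equation \eqref{CH0} is an integrable shallow water model \cite{CH} which, unlike the Korteweg--de Vries (KdV) equation, allows waves to break \cite{McK}. For KdV, a descending step turns into an undular bore, that is, an expanding modulated wave train \cite{GP,Kh,EGKT}. For CH with $a>b>0$ and $m>0$, the self-similar solutions of the Whitham equations \cite{AG} were found in \cite{GPT}. The corresponding long-time asymptotics is due to Minakov \cite{M15,M16}, who extended the Riemann--Hilbert analysis of \cite{BKST} to steps. His work is our starting point. The condition $m>0$ is essential there, and it excludes breaking. Eckhardt and Kostenko \cite{EK} integrated the conservative flow, which remains isospectral after breaking, for step-like data that decay strongly at one end.

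A bore in a channel, however, loses energy when it breaks. Between weak undular bores and strong turbulent ones there are bores with a breaking front followed by undulations \cite{Fa}. Benjamin and Lighthill \cite{BL} described a bore by a periodic wave train behind a front that dissipates some fraction of the classical shock loss. This fraction is a free parameter of their theory. For CH, loss of energy at breaking is described by the dissipative solutions of \cite{BC,GHR}. We know of no previous description of their long-time behaviour for step-like data.

We work under two assumptions.

\medskip\noindent\textbf{Assumption 1.} \emph{We have $a>0>b$, $u_0\in W^{2,\infty}(\R)$, $u_0-a\in H^1(\R_-)$ and $u_0-b\in H^1(\R_+)$. For some $r\ge0$, the function $m_0=u_0-u_0''$ is nonnegative on $(-\infty,-r)$ and nonpositive on $(r,\infty)$.}

\begin{com}
The last condition is automatic if $u_0''\to0$ at $\pm\infty$. On $[-r,r]$ the momentum may change sign in any way.
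\end{com}

\noindent\textbf{Assumption 2.} \emph{The function $u$ is a dissipative solution. This means that it is continuous on $\R\times[0,\infty)$, solves \eqref{CH} in distributions, and satisfies $\|u(\cdot,t)-u_0\|_{H^1}\le C_T$ and $u_x\le C_T$ for $t\le T$ and every $T$.}

\begin{com}
Such solutions are constructed in \cite{GHR}. Our results hold for each of them, so uniqueness is not needed.
\end{com}

\noindent\textbf{$\bullet$ Main result.}
The reflection $u(x,t)\mapsto-u(-x,t)$ preserves both assumptions and replaces $(a,b)$ by $(-b,-a)$. It is therefore enough to describe the case $a\ge|b|$. Put
\begin{equation}\label{speed}
\theta=\min\Bigl\{\frac12,\sqrt{\frac{|b|}{a-b}}\Bigr\},\qquad
s=\frac32(a+b)+\frac12(a-b)(1-2\theta)^2 .
\end{equation}
The solution develops a front of asymptotic speed $s$, and loses energy at the rate
\begin{equation}\label{rate}
8\theta^2(1-\theta)^2(a-b)^3
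\end{equation}
(Theorem \ref{T1}). For comparison, the shock of the long-wave equation $u_t+3uu_x=0$ has speed $\frac32(a+b)$ and loss rate $\frac12(a-b)^3$. The analogue of the Benjamin--Lighthill fraction is thus $16\theta^2(1-\theta)^2$.

If $a\le3|b|$, then $\theta=\frac12$, and the solution tends to $a$ behind the front and to $b$ ahead of it. If $a>3|b|$, there are three sectors (Theorem \ref{T2}):
\begin{itemize}
\item for $x/t<\zeta_0$, with $\zeta_0$ given by \eqref{zeta0}, the solution tends to $a$;
\item for $\zeta_0<x/t<s$ it is a modulated elliptic wave, with parameters determined by \eqref{whitham};
\item for $x/t>s$ it tends to $b$.
\end{itemize}
In this case the solution, seen from the front, tends to an explicit profile. It consists of a half-infinite periodic train of peakons whose first crest falls to the level $b$ with a vertical tangent (Theorem \ref{T3}). Convergence holds locally in $H^1$, in the mean over $x$ in the sectors and in the mean over $t$ at the front. We obtain neither rates of convergence nor the phase of the elliptic wave.

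The two halves of the front belong to Lenells' list of travelling waves \cite{Le}. Monotone cusped fronts that dissipate energy are known for non-dispersive regularizations of conservation laws \cite{PPDC,GJCP}. Fronts joining a periodic wave to a constant, followed by part of an undular bore, were found numerically and by modulation theory for conservative equations of fifth order \cite{SH}. Here such a pattern is derived from the Cauchy problem.

Since the scattering data no longer evolve explicitly, we do not use a Riemann--Hilbert problem. We regard each side of the front as an integrable system driven at its boundary, as was done for the forced Toda lattice in \cite{DKV}. The driving is unknown. The key step, Lemma \ref{key}, shows that the covariance of velocity and force at the boundary has a sign. The signs for the two sides are opposite, which forces equality, and equality determines everything. The wave train is then found from an obstacle problem of Lax--Levermore type \cite{LL} and an adaptation of Kotani's argument \cite{Ko}.

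Section \ref{S2} collects the facts about characteristics and Weyl functions. Section \ref{S3} determines the parameters of the front, and Section \ref{S4} the phase function. In Section \ref{S5} we solve the model problems that identify the local limits. The theorems are stated and proved in Section \ref{S6}. Sections \ref{S2}--\ref{S5} do not assume $a\ge|b|$, so they also apply to the reflected solution.

\section{Preliminaries}\label{S2}

\subsection{Characteristics and dissipation}

On bounded time intervals $P$ and $P_x$ are bounded, and $P_{xx}=P-u^2-\frac12u_x^2$. By the upper bound on $u_x$, the problem $y_t=u(y,t)$, $y(\xi,0)=\xi$ has a unique solution, and $y(\cdot,t)$ is a nondecreasing Lipschitz map of $\R$ onto $\R$. Put
\[
U(\xi,t)=u(y,t),\qquad Q(\xi,t)=(2P-u^2)(y,t),\qquad X_\pm(t)=y(\pm r,t).
\]
Let $w(\xi,t)$ solve
\begin{equation}\label{w}
w_{tt}=\tfrac14(U^2-Q)w,\qquad w(\xi,0)=1,\quad w_t(\xi,0)=\tfrac12u_0'(\xi),
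\end{equation}
and let $\tau(\xi)\in(0,\infty]$ be its first zero. This is the breaking time of the particle $\xi$.

\begin{lem}\label{char} (cf. \cite{Da,GHR,Ja})
\begin{enumerate}
\item[(a)] We have $U_t=-P_x(y,t)$. For every $t$ and almost every $\xi$,
\[
\bigl(y_\xi,\ U_\xi,\ u_x(y,t)^2y_\xi\bigr)=(w^2,\ 2ww_t,\ 4w_t^2)\,\mathbf 1_{t<\tau}.
\]
\item[(b)] The function $\tau$ is nonincreasing on $(-\infty,-r]$, and $m(\cdot,t)\ge0$ on $(-\infty,X_-(t))$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Integrating \eqref{CH} between $y$ and $y+\varepsilon$ gives
\[
\frac{\mathrm d}{\mathrm dt}\int_y^{y+\varepsilon}u\dd x=-\tfrac12\bigl(u(y+\varepsilon)-u(y)\bigr)^2-P(y+\varepsilon)+P(y).
\]
The square is at most $\varepsilon\int_y^{y+\varepsilon}u_x^2$. Dividing by $\varepsilon$ and letting $\varepsilon\to0$, we get $U_t=-P_x(y,t)$. The right side is absolutely continuous in $\xi$. By Fubini's theorem, for almost every $\xi$ the function $J=y_\xi$ satisfies
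\[
J_t=U_\xi=u_xJ,\qquad J_{tt}=(u^2-P+\tfrac12u_x^2)J .
\]
While $J>0$, these equations say that $\sqrt J$ solves \eqref{w}. Since $J_t\le C_TJ$, the function $J$ remains zero once it has vanished.

(b) By (a), the functions $U,Q$, and hence $w,w_t$, are Lipschitz in $\xi$. For $t<\tau$ we find
\[
2(ww_{t\xi}-w_tw_\xi)_t=\tfrac12(U^2-Q)_\xi w^2=(Uw^4)_t ,
\]
and therefore
\begin{equation}\label{wr}
2(ww_{t\xi}-w_tw_\xi)=Uw^4-m_0,\qquad t\le\tau .
\end{equation}
Zeros of $w(\xi,\cdot)$ are simple. So $\tau$ is continuous into $(0,\infty]$ and locally Lipschitz where finite, and there $\tau'=-w_\xi/w_t=-m_0/(2w_t^2)$. This gives the monotonicity.

It follows that $\{\xi<-r:\tau(\xi)>t\}$ is a half-line $(-\infty,\eta(t))$, which $y$ maps onto $(-\infty,X_-(t))$. On it $u_x=2w_t/w$, and \eqref{wr} becomes $m=m_0/w^4\ge0$.
\end{proof}

By (a), for $t<\tau$ we have
\[
(Uw^2)_t=-\tfrac12Q_\xi,\qquad (U^2w^2+4w_t^2)_t=-(UQ)_\xi ,
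\]
while $U_\xi=Q_\xi=0$ for $t>\tau$. Thus $\int u\dd x$ obeys a conservation law, and $\int(u^2+u_x^2)\dd x$ obeys one up to the loss
\begin{equation}\label{D}
D(t)=\int_{\{\tau\le t\}}4w_t(\xi,\tau(\xi))^2\dd\xi .
\end{equation}
Write $D=D_-+D_0+D_+$ for the contributions of $\xi<-r$, $|\xi|\le r$ and $\xi>r$. Then
\begin{align}
\Bigl[\int_{X_-}^{X_+}u\dd x\Bigr]_0^T&=\frac12\int_0^T\bigl(Q(-r,t)-Q(r,t)\bigr)\dd t,\label{mass}\\
\Bigl[\int_{X_-}^{X_+}(u^2+u_x^2)\dd x\Bigr]_0^T+D_0(T)&=\int_0^T\bigl((UQ)(-r,t)-(UQ)(r,t)\bigr)\dd t .\label{energy}
\end{align}

\subsection{Lax pair, Weyl solutions, Weyl functions}

We take the Lax pair in the form
\[
-\psi_{xx}+\tfrac14\psi=\frac m{2\lambda}\psi,\qquad \psi_t=-(\lambda+u)\psi_x+\tfrac12u_x\psi .
\]
Up to a factor, $\lambda$ is the reciprocal of the usual spectral parameter. As in \cite{EK}, rough coefficients are handled by a quasi-derivative. For $\varphi=\lambda\psi_x-\frac12u_x\psi$ and $\Psi=(\psi,\varphi)^{\mathsf T}$ the first equation becomes
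\begin{equation}\label{X}
\Psi_x=\mathcal A\Psi,\qquad
\mathcal A=\frac1\lambda\begin{pmatrix}\frac12u_x&1\\[2pt] \frac14(\lambda^2-2\lambda u-u_x^2)&-\frac12u_x\end{pmatrix}.
\end{equation}
Along a characteristic, the second becomes
\begin{equation}\label{Tsys}
\Psi_t=B\Psi,\qquad B=-\begin{pmatrix}0&1\\V&0\end{pmatrix},\qquad V=\tfrac14\bigl((\lambda-U)^2-Q\bigr).
\end{equation}
Let $\|v\|_*=\sup_x\|v\|_{H^1(x,x+1)}$.

\begin{lem}\label{weyl}
Let $v$ be real and let $\Lambda\ge C_0\|v\|_*$, where $C_0$ is an absolute constant. For $\lambda\notin[-\Lambda,\Lambda]$, system \eqref{X} with $u=v$ has a solution with $\psi\in H^1(\R_-)$, unique up to a factor, and $\psi$ has no zeros. Put
\[
M_-=\varphi/\psi,\qquad k_-=\psi_x/\psi,\qquad I(x)=\int_{-\infty}^x\bigl(|\psi_x|^2+\tfrac14|\psi|^2\bigr).
\]
\begin{enumerate}
\item[(a)] There is a measure $\sigma=\sigma_x\ge0$ on $[-\Lambda,\Lambda]$, of mass at most $\Lambda^2$, such that
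\begin{equation}\label{herg}
M_-(x;\lambda)=\frac{\lambda-v(x)}2-\int\frac{\mathrm d\sigma(\mu)}{\lambda-\mu}.
\end{equation}
On sets where $\|v\|_*$ is bounded, $M_-$ depends continuously on $v\in H^1_{\rm loc}$.
\item[(b)] We have $|\psi|^2\Im M_-=I\Im\lambda$ and $\frac12|\psi|^2\le I\le C|\psi|^2$, with $C=C(\lambda,\Lambda)$. The solution $\Psi$ decays exponentially at $-\infty$.
\item[(c)] Let $v-v''\ge0$ on $(-\infty,x_0)$. For $x\le x_0$ one may replace $[-\Lambda,\Lambda]$ by $[0,\Lambda]$. For $\Im\lambda>0$ and almost all $x<x_0$,
\[
0\le\Im M_--\tfrac12\Im\lambda\le\Lambda\Im k_- .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Give $H^1(-\infty,x)$ the scalar product $(f,g)=\int(f'\bar g'+\frac14f\bar g)$. The form
\[
\mathfrak b(f,g)=\frac12\int_{-\infty}^x\bigl(vf\bar g+v'(f\bar g)'\bigr)
\]
defines a self-adjoint operator $K$ with $\|K\|\le\Lambda$. The $H^1$ solutions of \eqref{X} are characterized by
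\begin{equation}\label{weak}
\lambda(\psi,g)-\mathfrak b(\psi,g)=\varphi(x)\overline{g(x)}\quad\text{for all }g .
\end{equation}
The orthogonal complement of $H_0^1$ is spanned by $\chi=\exp((\cdot-x)/2)$, and $(\chi,\chi)=\frac12$, $\mathfrak b(\chi,\chi)=\frac12v(x)$. Let $K_0$ be the compression of $K$ to $H_0^1$, and $f$ the projection of $K\chi$ onto $H^1_0$. Off the spectrum of $K_0$ no nontrivial $H^1$ solution vanishes at $x$, and the one with $\psi(x)=1$ is $\psi=\chi+\psi_0$, where $\psi_0=(\lambda-K_0)^{-1}f$.

Taking $g=\chi$ in \eqref{weak} gives \eqref{herg}, with $\sigma$ the spectral measure of $K_0$ and $f$. Continuity holds because $K$ depends strongly continuously on $v$. Taking $g=\psi$, and using $\|\psi\|^2=\frac12+\|\psi_0\|^2$, we get the two relations in (b). The decay follows from $I_x\ge\frac14|\psi|^2\ge I/(4C)$.

In case (c), $K_0\ge0$. For almost all $x$, the form $\mathfrak b_0(f,g)=\mathfrak b(f,g)-\frac12(v'f\bar g)(x)$ equals $\frac12\int(v-v'')f\bar g$ and is nonnegative. By \eqref{weak}, $\lambda k_-=\lambda\|\psi\|^2-\mathfrak b_0(\psi,\psi)$ and $\lambda\|\psi_0\|^2=\mathfrak b_0(\psi,\psi_0)$. The Cauchy--Schwarz inequality gives $|\lambda|^2\|\psi_0\|^2\le\Lambda\mathfrak b_0(\psi,\psi)$. Multiplying by $\Im\lambda/|\lambda|^2$ yields the claim.
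\end{proof}

For the solution that lies in $H^1(\R_+)$ we put $M_+=-\varphi/\psi$ and $k_+=\psi_x/\psi$. By the change $x\mapsto-x$, $M_+$ also has the form \eqref{herg}. For $v\equiv a$ we have $k_-=\kappa_a$ and $M_-=\lambda\kappa_a$, where
\[
\kappa_a(\lambda)=\tfrac12\sqrt{1-2a/\lambda},\qquad\lambda\notin[0,2a].
\]

Breaking destroys the compatibility of \eqref{X} and \eqref{Tsys}, but the defect is explicit. In the variable $\xi$, system \eqref{X} reads $\Psi_\xi=A\Psi$, with
\[
A=\frac{\mathbf 1_{t<\tau}}\lambda\begin{pmatrix}ww_t&w^2\\ \frac14(\lambda^2-2\lambda U)w^2-w_t^2&-ww_t\end{pmatrix}.
\]
Given a solution of \eqref{X} at time $t_0$, continue it along each characteristic by \eqref{Tsys}. We call the resulting $\Psi(\xi,t)$ the \emph{transported solution}.

\begin{lem}\label{transport}
For almost all $\xi$, the defect $Z=\Psi_\xi-A\Psi$ vanishes unless $t_0<\tau(\xi)\le t$. In that case it solves $Z_t=BZ$, with $Z=(0,-w_t^2\psi/\lambda)^{\mathsf T}$ at $t=\tau$.
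\end{lem}

\begin{proof}
For $t<\tau$, Lemma \ref{char} gives $V_\xi=(2U-\lambda)ww_t+\frac12U_tw^2$. With \eqref{w}, this yields $A_t-B_\xi+AB-BA=0$. For $t>\tau$ the same identity holds because $A=B_\xi=0$. Hence $Z_t=BZ$ for $t\ne\tau$, and $Z=0$ at $t_0$. At $t=\tau$ the function $\Psi_\xi$ is continuous, so $Z$ jumps by $A(\tau-)\Psi$.
\end{proof}

\subsection{A priori estimates}

\begin{lem}\label{apriori}
We have $\sup_t\|u(\cdot,t)\|_*<\infty$, and $\int_{X_-(t)}^{X_+(t)}u\dd x=o(t)$ as $t\to\infty$.
\end{lem}

\begin{proof}
Let $\lambda>0$, and write a real transported solution with $t_0=0$ as $\Psi=\rho(\sin\vartheta,\cos\vartheta)^{\mathsf T}$. Then
\begin{equation}\label{pruefer}
\vartheta_t=-\cos^2\vartheta+V\sin^2\vartheta .
\end{equation}
For $t\ge\tau$ the Wronskian $\varphi Z_1-\psi Z_2$ keeps the value $w_t^2\psi^2/\lambda\ge0$ that it has at $\tau$. So $\vartheta(\cdot,t)$ is a supersolution of the equation for the angle of the true system $\Psi_\xi=A\Psi$. Consequently, if the angle $\tilde\vartheta$ of a true solution equals $\vartheta$ at $\xi_1$, then $\tilde\vartheta\le\vartheta$ for $\xi\ge\xi_1$. By \eqref{X}, $\tilde\vartheta$ crosses multiples of $\pi$ only upwards.

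We also use Jacobi's inequality. If \eqref{X} has a real solution without zeros on an interval, then for smooth real $f$ supported there,
\begin{equation}\label{jacobi}
\frac1{2\lambda}\int mf^2=\int\bigl(\tfrac14f^2+2kff'-k^2f^2\bigr)\le\int\bigl(\tfrac14f^2+f'^2\bigr),\qquad k=\psi_x/\psi .
\end{equation}

For the first assertion, fix $\lambda>\max\{2a,2|b|,C_0\|u_0\|_*\}$ and transport the positive solution given by Lemma \ref{weyl} at $t=0$. Then $0<\vartheta(\xi,0)<\pi$, so $\vartheta(\xi,T)<\pi$ by \eqref{pruefer}. As $\xi\to-\infty$, we have $M_-(\xi)\to\lambda\kappa_a$ at $t=0$, and $V\to(\lambda\kappa_a)^2$ in $L^1(0,T)$. Hence $\psi(\xi,t)/\psi(\xi,0)\to\exp(-\lambda\kappa_at)$ uniformly on $[0,T]$, and $\vartheta(\xi_1,T)>0$ for all sufficiently negative $\xi_1$.

By comparison, there is at time $T$ a true solution without zeros to the right of $y(\xi_1,T)$. So \eqref{jacobi} holds for all $f\in C_c^\infty(\R)$, and by reflection it holds with $-m$ in place of $m$. Polarization gives $\|m\|_{H^{-1}(x,x+2)}\le C\lambda$ for every $x$. Therefore $\|u(\cdot,T)\|_*\le C\lambda$.

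For the second assertion we may assume $X_+(t)-X_-(t)>2$. Choose $\xi_1<\xi_2$ in $[-r,r]$, with $\tau(\xi_j)>t$, whose images lie within distance $1$ of $X_-(t)$ and $X_+(t)$. At $\lambda=0$, system \eqref{Tsys} is equation \eqref{w}, which at $\xi_j$ has a positive solution on $[0,t]$. Every solution then has at most one zero there, and its angle changes by less than $2\pi$.

Given $L>1$, choose $\lambda\in(0,1/L)$ so small that solutions of \eqref{pruefer} for $\lambda$ and for $0$ with equal data differ by at most $\pi$ during a time $L$. This choice is uniform, because $U$ and $Q$ are bounded. Then
\[
|\vartheta(\xi_j,t)-\vartheta(\xi_j,0)|\le3\pi(t/L+1).
\]
By comparison, some true solution has at most $6t/L+C_\lambda$ zeros between $y(\xi_1,t)$ and $y(\xi_2,t)$. On each zero-free interval $J$, apply \eqref{jacobi} to a standard cut-off $f$. Since $\int mf^2=\int u\,(f^2-(f^2)'')$, this gives $\int_Ju\le\frac12\lambda|J|+C$. Summing over $J$,
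\[
\int_{X_-}^{X_+}u\dd x\le Ct/L+C_\lambda .
\]
Here $L$ is arbitrary. The lower bound follows by reflection.
\end{proof}

From now on we fix $\Lambda>\max\{2a,\,C_0\sup_t\|u(\cdot,t)\|_*\}$.

\subsection{Evolution of the left Weyl solution}

Let $\Omega=\{(x,t):t\ge0,\ x\le X_-(t)\}$, and let $M(t;\lambda)$ be the function $M_-$ of $u(\cdot,t)$ at $x=X_-(t)$. By Lemmas \ref{char} and \ref{weyl}, it is holomorphic off $[0,\Lambda]$.

\begin{lem}\label{evol}
Let $\lambda\notin[0,\Lambda]$. The solutions of Lemma \ref{weyl} can be normalized so that $\psi(-r,0)=1$, equation \eqref{Tsys} holds along characteristics inside $\Omega$, and along $x=X_-(t)$
\begin{equation}\label{bdry}
\mathrm d\psi=-\varphi\dd t,\qquad \mathrm d\varphi=-V\psi\dd t+\frac{\psi}{4\lambda}\dd D_- .
\end{equation}
In particular,
\begin{equation}\label{ric}
\log\psi(X_-(T),T)=-\int_0^TM\dd t,\qquad \mathrm dM=(M^2-V)\dd t+\frac{\mathrm dD_-}{4\lambda}.
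\end{equation}
\end{lem}

\begin{proof}
Transport the solution from $t=0$. For $\xi<\eta(t)$ the defect vanishes. So at time $t$ we obtain a solution of \eqref{X} on $x<X_-(t)$, and it still decays exponentially. Its boundary value is
\[
\Psi(\eta(t),t)=\Psi(-r,t)-\int_{\eta(t)}^{-r}Z(\xi,t)\dd\xi .
\]
Since $\tau$ is monotone, each $\xi$ in the integral follows the curve $X_-$ from the time $\tau(\xi)$ on. At that time $\psi(\xi,\tau)=\psi(\eta(\tau),\tau)$, because $Z_1=0$ for particles that are just breaking. By Lemma \ref{transport} and \eqref{D}, the last display is Duhamel's formula for \eqref{bdry}.
\end{proof}

Here and below, $\log\psi$ is the continuous branch on $\Omega$ that vanishes at $(-r,0)$. The next lemma carries the information about the left background into $\Omega$.

\begin{lem}\label{cone}
Let $(x_n,T_n)\in\Omega$, $T_n\to\infty$, $x_n/T_n\to\zeta$, and $T_n^{-1}\log\psi(x_n,T_n;\lambda)\to g(\lambda)$. Then, for $\Im\lambda>0$ and $|\lambda|\le2\Lambda$,
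\[
\Re g\ge-C\Re\kappa_a,\qquad \Im g+\tfrac12\Im\lambda\ge-C\Im\kappa_a,
\]
with $C$ independent of $\lambda$.
\end{lem}

\begin{proof}
Let $c_*=3\sup|u|+4\Lambda$. From $I\Im\lambda=\Im(\varphi\bar\psi)$ and \eqref{Tsys} we get
\[
I_t+uI_x=\tfrac12(u-\Re\lambda)|\psi|^2 .
\]
As $I_x\ge\frac14|\psi|^2$, it follows that $I_t+c_*I_x\ge0$. Lemma \ref{weyl}(c) gives
\[
(\partial_t+c_*\partial_x)\bigl(\arg\psi+\tfrac t2\Im\lambda\bigr)=-\Im M_-+\tfrac12\Im\lambda+(c_*-u)\Im k_-\ge0 .
\]
The segment from $(x_n-c_*T_n,0)$ to $(x_n,T_n)$ lies in $\Omega$. By the continuity in Lemma \ref{weyl}(a), $\log\psi(x,0)=\kappa_ax+o(|x|)$ as $x\to-\infty$. Since $I$ is comparable to $|\psi|^2$, both claims follow with $C=c_*-\zeta$.
\end{proof}

\section{Equations for the parameters of the front}\label{S3}

Take a sequence $T\to\infty$ and write $\av F=\lim T^{-1}\int_0^TF\dd t$, passing to subsequences as needed. Along $\xi=\pm r$, put
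\[
s_\pm=\av U,\qquad q_\pm=\av Q,\qquad \Gamma_\pm=\av{UQ}-s_\pm q_\pm,\qquad e_\pm=\lim D_\pm(T)/T .
\]
The numbers $e_\pm$ are finite by \eqref{ric} and reflection. Let $\bar M(\lambda)=\av{M(\cdot\,;\lambda)}$, and define
\[
f_a(s)=\begin{cases}3a^2-2as,&s\le a,\\ (2a-s)^2,&a\le s\le2a,\\ 0,&s\ge2a.\end{cases}
\]

\begin{lem}\label{key}
We have $q_-\ge0$ and $\Gamma_-\le0$. If $\Gamma_-=0$, then
\begin{equation}\label{Mbar2}
4\bar M^2=(\lambda-s_-)^2-q_--\frac{e_-}\lambda,\qquad q_-=f_a(s_-),\qquad e_-=2a(a-s_-)_+^2,
\end{equation}
and
\begin{equation}\label{Mbar}
\bar M=\begin{cases}\kappa_a(\lambda)(\lambda+a-s_-),&s_-\le a,\\[2pt]
\frac12\sqrt{(\lambda-2s_-+2a)(\lambda-2a)},&a<s_-<2a.\end{cases}
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1.} The function $\bar M$ has the form \eqref{herg}, with $s_-$ in place of $v(x)$ and with an averaged measure $\bar\sigma$. By \eqref{ric}, Lemma \ref{cone} applies to $g=-\bar M$. Hence $\bar\sigma$ is supported in $[0,2a]$, it has a density bounded by $C\mu^{-1/2}$, and
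\begin{equation}\label{sign}
\Re\bar M(\mu+i0)\le0\quad\text{for almost all }\mu\in(0,2a).
\end{equation}

\textbf{Step 2.} Let $\sigma_0(t)$ be the total mass of the measure of $M(t;\cdot)$. The terms of order $\lambda^0$ at infinity in \eqref{ric} give
\begin{equation}\label{Ut}
U_t=2\sigma_0-\tfrac12Q .
\end{equation}
Since $U$ is bounded, it follows that $q_-=4\av{\sigma_0}\ge0$ and $\av{(U-s_-)\sigma_0}=\frac14\Gamma_-$. Define
\[
W(\lambda)=\av{(M-\bar M)^2}-\tfrac14\av{(U-s_-)^2}.
\]
By \eqref{herg}, $\lambda W\to\frac14\Gamma_-$ as $\lambda\to\infty$. Averaging \eqref{ric} gives $\av{M^2}=\av V-e_-/(4\lambda)$, that is,
\begin{equation}\label{W}
W=\frac14\Bigl((\lambda-s_-)^2-q_--\frac{e_-}\lambda\Bigr)-\bar M^2 .
\end{equation}

\textbf{Step 3.} By \eqref{sign} and \eqref{W}, the boundary value $\Im W=-2\Re\bar M\Im\bar M$ is nonnegative almost everywhere on $(0,2a)$ and zero elsewhere.

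By Step 1, the Cauchy transform of $\bar\sigma$ lies in the Hardy space $\mathcal H^{3/2}$ of the upper half-plane. Those of $\mu\dd\bar\sigma$ and $\mu^2\dd\bar\sigma$ lie in $\mathcal H^{3/2}\cap\mathcal H^3$. Writing $\lambda\bar M^2=(\lambda\bar M)\bar M$, we see that $\lambda W$ is a real polynomial plus an element of $\mathcal H^1+\mathcal H^{3/2}$. Therefore
\[
\lambda W(\lambda)=\frac{\Gamma_-}4+\frac1\pi\int_0^{2a}\frac{\mu\Im W(\mu+i0)}{\mu-\lambda}\dd\mu .
\]
For $\lambda<0$ the function $M$ is real, so $\lambda W(\lambda)\le\frac14|\lambda|\av{(U-s_-)^2}$. Letting $\lambda\uparrow0$, we obtain
\[
\frac{\Gamma_-}4+\frac1\pi\int_0^{2a}\Im W(\mu+i0)\dd\mu\le0 .
\]
Thus $\Gamma_-\le0$, and $\Gamma_-=0$ implies $W\equiv0$.

\textbf{Step 4.} Let $W\equiv0$. Then $4\lambda\bar M^2$ is a monic real cubic. The support of $\bar\sigma$ is a finite union of intervals, and $\bar M$ vanishes at their nonzero endpoints. Off the support, $\bar M$ is real and strictly increasing on the real axis. So it is positive after any of these intervals and cannot return to zero. By \eqref{sign}, the support is empty or equals $[\mu_1,2a]$ for some $\mu_1\ge0$.

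If it is empty, then $\bar M=\frac12(\lambda-s_-)$, so $q_-=e_-=0$, and $s_-\ge2a$ by \eqref{sign}.

If $\mu_1>0$, then $\bar M$ is regular at $0$, so $e_-=0$. The roots of $(\lambda-s_-)^2-q_-$ are $\mu_1$ and $2a$. This gives $a<s_-<2a$ and $q_-=(2a-s_-)^2$.

If $\mu_1=0$, the cubic is $\lambda-2a$ times a quadratic that is nonnegative on $\R$. It has no nonreal roots, since $\Im\bar M\ne0$ off $\R$. Hence $\bar M=\kappa_a(\lambda)(\lambda-\lambda_*)$, and $\bar\sigma\ge0$ forces $\lambda_*\le0$. Comparing coefficients gives $\lambda_*=s_--a$, $q_-=3a^2-2as_-$ and $e_-=2a\lambda_*^2$.
\end{proof}

The function $f_a(s)-f_{|b|}(-s)$ is strictly decreasing, and its root lies in $(2b,2a)$. From now on $s$ denotes this root. We check in Section \ref{S6} that it agrees with \eqref{speed}.

\begin{lem}\label{match}
As $t\to\infty$,
\[
\frac{X_\pm(t)}t\to s,\qquad \frac{D_-(t)}t\to2a(a-s)_+^2,\qquad \frac{D_0(t)}t\to0,\qquad \frac{D_+(t)}t\to2|b|(s-b)_+^2 .
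\]
Moreover, $t^{-1}\int_0^tM$ tends to the function \eqref{Mbar} with $s_-=s$.
\end{lem}

\begin{proof}
By \eqref{mass} and Lemma \ref{apriori}, $q_-=q_+=:q$. Lemma \ref{key} and its reflection give $q\ge0$ and $\Gamma_-\le0\le\Gamma_+$. Clearly $s_-\le s_+$. Now \eqref{energy} yields
\[
0\le\limsup\frac{D_0(T)}T\le\Gamma_--\Gamma_+-(s_+-s_-)q .
\]
All three terms on the right are nonpositive, so all vanish. By Lemma \ref{key}, $q=f_a(s_-)=f_{|b|}(-s_+)$. If $q=0$, then $s_-\ge2a>2b\ge s_+$, which is impossible. Hence $s_-=s_+=s$. The limits are given by Lemma \ref{key} and do not depend on the sequence.
\end{proof}

We say that $F(t)\to F_0$ \emph{in the mean} if $T^{-1}\int_0^T|F-F_0|\dd t\to0$. For bounded $F$, this is the same as convergence outside a set of times of density zero. The functions \eqref{herg} form a normal family. So for them, convergence on a set of $\lambda$ with an accumulation point implies convergence for all $\lambda$ and of the coefficients at infinity.

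\begin{lem}\label{steady}
If $s<a$, then $U(-r,t)\to s$ and $M(t;\cdot)\to\bar M$ in the mean.
\end{lem}

\begin{proof}
Let $N_\lambda=M(t;\lambda)-\bar M(\lambda)$ for $-1<\lambda<0$. Since $W\equiv0$, the number $\av{N_\lambda^2}=\frac14\av{(U-s)^2}=:\varkappa^2$ does not depend on $\lambda$. We must show that $\varkappa=0$.

Since $e_->0$, we have $\bar M(\lambda)\sim\frac12\sqrt{e_-/|\lambda|}$ as $\lambda\uparrow0$. By \eqref{herg}, $-C\le M\le C/|\lambda|$. Equations \eqref{ric} and \eqref{Mbar2} give
\[
\lambda\dd N_\lambda=\lambda\bigl((M+\bar M)N_\lambda+O(1)\bigr)\dd t+\tfrac14(\mathrm dD_--e_-\dd t),
\]
uniformly in $\lambda$. The last term does not depend on $\lambda$, so it cancels in $z=N_\lambda-(\lambda'/\lambda)N_{\lambda'}$, where $\lambda<\lambda'<0$. We get
\[
z_t=(M+\bar M)(\lambda)\,z+O(1)+\rho,\qquad
|\rho|\le C_\lambda|\lambda'|\bigl(1+|\bar M(\lambda')N_{\lambda'}|+N_{\lambda'}^2\bigr).
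\]
Thus $\av{|\rho|}\le C_\lambda|\lambda'|^{1/2}$, and $|z|\le C_\lambda$. Multiply by $z$, average, and let $\lambda'\uparrow0$. Since $\av{zz_t}=0$ and $\av{z^2}\to\varkappa^2$, we find $(\bar M(\lambda)-C)\varkappa^2\le C\varkappa$. Letting $\lambda\uparrow0$ gives $\varkappa=0$.
\end{proof}

\begin{lem}\label{behind}
If $s>a$, then the function $M_-$ of $u(\cdot,t)$ at $x=X_+(t)$ tends to $\bar M$ in the mean.
\end{lem}

\begin{proof}
Call this function $N(t)$. Fix $L>0$ and a nonreal $\lambda$ with $\Re\bar M(\lambda)>0$. Lemma \ref{steady} applies to the reflected solution, because $-s<|b|$. Combine it with \eqref{Ut} and Lemma \ref{match}. As $t_0\to\infty$ outside a set of density zero,
\begin{gather*}
V(r,t_0+\cdot)\to\tfrac14\bigl((\lambda-s)^2-f_a(s)\bigr)=\bar M^2\quad\text{weak-$*$ in }L^\infty(0,L),\\
[D_-+D_0]_{t_0}^{t_0+L}\to0 .
\end{gather*}
Transport the left Weyl solution from $t_0$ to $t_1=t_0+L$, with $\Psi(r,t_0)=(1,N(t_0))^{\mathsf T}$. Compare it with the true one at $t_1$, normalized to be $(1,N(t_1))^{\mathsf T}$ at $\xi=r$. Both are bounded by $C_L$ for $\xi\le r$ and decay at $-\infty$. By Lemma \ref{transport}, their Wronskian at $\xi=r$ is bounded by $C_L\int_{-\infty}^r|Z|\dd\xi$, which tends to zero.

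Solving \eqref{Tsys} with the limiting coefficient $\bar M^2$, we conclude that
\[
(\bar M+N(t_1))(\bar M-N(t_0))\exp(L\bar M)-(\bar M-N(t_1))(\bar M+N(t_0))\exp(-L\bar M)\to0 .
\]
Since $|\bar M+N|\ge|\Im\lambda|$, this gives $|N(t_0)-\bar M|\le C\exp(-2L\Re\bar M)+o(1)$. The constant $C$ does not depend on $L$, which is arbitrary.
\end{proof}

\section{Phase functions}\label{S4}

\subsection{The left and the middle phase function}

Put $\ell=2(s-a)_+\in[0,2a)$. By \eqref{Mbar}, the support of $\bar\sigma$ is $[\ell,2a]$. We use the slow variable $\zeta=x/t$. The phase function of the constant state $a$ is
\[
g_l(\lambda,\zeta)=\kappa_a(\lambda)(\zeta-\lambda-a),\qquad
\partial_\lambda g_l=\kappa_a'(\lambda)\Bigl(\zeta-a+\lambda-\frac{\lambda^2}a\Bigr).
\]
The trailing edge will be the least group velocity on $[0,\ell]$,
\begin{equation}\label{zeta0}
\zeta_0=\min_{0\le\mu\le\ell}\Bigl(a-\mu+\frac{\mu^2}a\Bigr)=
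\begin{cases}a-\ell+\ell^2/a,&\ell\le a/2,\\ 3a/4,&\ell\ge a/2.\end{cases}
\end{equation}

Let $\ell>0$. For parameters $0<\alpha<\gamma<\beta\le\delta$ with $\beta=\min\{\delta,\ell\}$, define
\begin{equation}\label{gm}
g_m(\lambda)=-\int_{2a}^\lambda\frac{(\mu-\alpha)(\mu-\gamma)(\mu-\delta)}{2\mu\sqrt{R(\mu)}}\dd\mu,
\qquad R(\mu)=\mu(\mu-\alpha)(\mu-\beta)(\mu-2a).
\end{equation}
The root is cut along $[0,\alpha]\cup[\beta,2a]$ and behaves like $\mu^2$ at infinity. The equations for the parameters are
\begin{equation}\label{whitham}
\int_\alpha^\beta\mathrm dg_m=0,\qquad g_m(\lambda)=\frac{\zeta-\lambda}2+O(\lambda^{-1})\quad(\lambda\to\infty).
\end{equation}
The second condition removes a logarithm and fixes a constant, so there are three equations for $\alpha,\gamma,\delta$.

\begin{com}
When $\delta=\beta$, both $\alpha$ and $\beta$ move with $\zeta$, as in the genus two zone of \cite{M16}. When $\delta>\beta$, the branch point $\beta$ is held at the value $\ell$ selected by the front.
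\end{com}

\subsection{Unique solvability and convergence}

We shall use the following elementary fact. Let $F$ be holomorphic in a punctured neighbourhood of a real point $p$. Then
\begin{equation}\label{laurent}
|F|\le\frac{C|\lambda-p|^{j}}{|\Im\lambda|}\quad\text{implies}\quad F=O(|\lambda-p|^{j-1}),\qquad j\in\R .
\end{equation}
The same holds near infinity. To see this, estimate the Laurent coefficients of $(1-(\lambda-p)^2/\rho^2)F$ on the circle $|\lambda-p|=\rho$.

\begin{lem}\label{phase}
For $\zeta<s$ and $\lambda\notin[0,\Lambda]$, the limit
\[
g(\lambda,\zeta)=\lim_{T\to\infty}T^{-1}\log\psi(\zeta T,T;\lambda)
\]
exists. If $\ell=0$ or $\zeta\le\zeta_0$, then $g=g_l$. If $\ell>0$ and $\zeta_0<\zeta<s$, then \eqref{whitham} has exactly one solution, and $g=g_m$. In this case $\alpha(\zeta)$ is nonincreasing, $\beta(\zeta)$ is nondecreasing, and $(\alpha,\beta)\to(0,\ell)$ as $\zeta\uparrow s$.
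\end{lem}

\begin{proof}
We have $|\int_x^{x'}k_-|\le C_\lambda(1+|x-x'|)$. So every sequence $T\to\infty$ has a subsequence along which the limit $g$ exists locally uniformly, and $g(\cdot,s)=-\bar M$. It suffices to identify such limits. Put $G=\Re g$. Since $I$ increases with $x$, $G$ is nondecreasing in $\zeta$.

\textbf{Step 1. Two subharmonic functions.} Consider a path of length $O(T)$ in $\Omega$, made of an arc of $X_-$, a horizontal segment, or both. Let $\mathcal T(\lambda)\in SL_2(\C)$ be the transfer matrix of \eqref{bdry} and \eqref{X} along it. It is holomorphic in $\C\setminus\{0\}$. So $T^{-1}\log\|\mathcal T\|$ is subharmonic and nonnegative there. By Gronwall's inequality it is bounded on compact sets, uniformly in $T$.

For nonreal $\lambda$, one solution along the path is $\Psi$, and $|\Psi|$ is comparable to $|\psi|$. A second one is $h\Psi+(0,1/\psi)^{\mathsf T}$. Here $h$ starts from zero, $\mathrm dh=-\psi^{-2}\dd t$ on the arc, and $\mathrm dh=\lambda^{-1}\psi^{-2}\dd x$ on the segment. Suppose that $T^{-1}\log|\psi|$ tends to $G_0$ and $G_1$ at the ends of the path, and is at least $\min\{G_0,G_1\}-o(1)$ along it. Then
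\[
T^{-1}\log\|\mathcal T\|\to|G_1-G_0| .
\]
The upper bound comes from these two solutions. The lower bound comes from $\Psi$ and $\|\mathcal T\|=\|\mathcal T^{-1}\|$.

By monotonicity, this applies to horizontal segments. It also applies to the path from $(-r,0)$ along $X_-$ up to time $T$ and then left to $\zeta T$. Indeed, along the arc the limit of $T^{-1}\log|\psi|$ goes linearly from $0$ to $G(\lambda,s)$, by Lemma \ref{match}, and afterwards it decreases to $G(\lambda,\zeta)$. By dominated convergence, the functions
\begin{equation}\label{subh}
G(\cdot,\zeta')-G(\cdot,\zeta)\quad(\zeta<\zeta'\le s)\qquad\text{and}\qquad|G(\cdot,\zeta)|
\end{equation}
have nonnegative distributional Laplacians in $\C\setminus\{0\}$. The first is $O(\zeta'-\zeta)$ on compact subsets of this domain.

\textbf{Step 2. The obstacle problem.} Fix $\zeta$, and let $\Xi=-\bar M-g$. This is the limit of $T^{-1}\int_{\zeta T}^{X_-}k_-\dd x$. It tends to $\frac12(s-\zeta)$ at infinity, and $0\le\Im\Xi\le C\Im\kappa_a$ in the half-disc of Lemma \ref{cone}. Hence
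\[
\Xi=\frac{s-\zeta}2-\int_0^{2a}\frac{N(\mu)\dd\mu}{\lambda-\mu},\qquad 0\le N\in L^1 .
\]
The Laplacian of $\Re\Xi$ is $-2\pi N'$, carried by the real axis. By \eqref{subh}, $n=-N'$ is a nonnegative measure on $(0,2a]$. Thus
\begin{equation}\label{pot}
g=-\bar M-\frac{s-\zeta}2-\int\log\Bigl(1-\frac\mu\lambda\Bigr)\dd n(\mu),\qquad\int\mu\dd n<\infty .
\end{equation}
In particular, $g=\frac12(\zeta-\lambda)+O(\lambda^{-1})$.

Formula \eqref{pot} defines $G$ as a lower semicontinuous function on $\C\setminus\{0\}$, equal on the real axis to its vertical limits. By Lemma \ref{cone} and monotonicity, $0\le G\le-\Re\bar M$ on $(0,2a]$. Hence $G=0$ on $[\ell,2a]\setminus\{0\}$.

Near $(0,\ell)$ the function $G$ is superharmonic. Near the open set $O=\{\mu\in(0,\ell):G(\mu)>0\}$ it equals $|G|$, so by \eqref{subh} it is harmonic there. Thus $G=0$ on the support of $n$ in $(0,2a]$. A logarithmic potential whose restriction to the support of its measure is continuous is continuous everywhere \cite[Theorem 3.1.3]{Ra}. Therefore $G$ is continuous on $\C\setminus\{0\}$.

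\textbf{Step 3. There is at most one gap.} Let $\ell>0$. We have $n\ne0$, because $G$ and $\Re\bar M$ both vanish on $[\ell,2a]$. The set $O$ contains no interval $(0,\varepsilon)$, since otherwise \eqref{pot} would give $G\to-\infty$ at $0$. So $G$ vanishes at both ends of each component of $O$ and has a maximum inside it.

Let $H=2\lambda\bar M\,\partial_\lambda g$. By \eqref{pot} and \eqref{Mbar},
\[
H=-\frac{\lambda(\lambda-s)}2-2\bar M(\lambda)\int\frac{\mu\dd n}{\lambda-\mu}
=-\frac{\lambda(\lambda-s)}2+\int_{(0,\ell)}\frac{2|\bar M(\mu)|\mu\dd n}{\lambda-\mu}+H_1 ,
\]
where the second equality defines $H_1$. As $\bar M<0$ on $(0,\ell)$, the function $H_1$ is holomorphic off $[\ell,2a]$. It extends across $(\ell,2a)$ by reflection, because $\bar M$ and $\partial_\lambda g$ are both imaginary there. At $\ell$ and $2a$ it satisfies the hypothesis of \eqref{laurent} with $j=\frac12$, and it is bounded at infinity. Hence $H_1$ is constant.

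At a maximum of $G$ in $O$ we have $H=0$ and $H'\ge0$. Suppose there are two such points $\mu_1,\mu_2$. The third divided difference of $H$ at $\mu_1,\mu_1,\mu_2,\mu_2$ is then
\[
0\le\frac{H'(\mu_1)+H'(\mu_2)}{(\mu_1-\mu_2)^2}=-\int_{(0,\ell)}\frac{2|\bar M(\mu)|\mu\dd n}{(\mu_1-\mu)^2(\mu_2-\mu)^2}.
\]
So the integral vanishes, and $H$ is a quadratic with two double roots. This is impossible. Therefore $O=\emptyset$ or $O=(\alpha,\beta)$ with $0<\alpha<\beta\le\ell$.

\textbf{Step 4. Explicit form.} Let $O=(\alpha,\beta)$. The function $p=-2\lambda\sqrt R\,\partial_\lambda g$ is holomorphic off $\{0,\alpha,\beta,2a\}$ by reflection. These points are removable by \eqref{pot} and \eqref{laurent}. So $p$ is a monic cubic.

On $(\alpha,\beta)$ the derivative $G'$ has the sign of $p$. The boundary value $\Im\partial_\lambda g(\mu+i0)$ has the sign of $-p$ on $(0,\alpha)$ and the sign of $p$ on $(\beta,2a)$. Superharmonicity near $(0,\ell)$ means that this boundary value is nonnegative there, that is,
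\[
p\le0\ \text{ on }(0,\alpha),\qquad p\ge0\ \text{ on }(\beta,\ell).
\]
Positivity of $G$ in the gap gives $p(\alpha)\ge0\ge p(\beta)$, and a root $\gamma\in(\alpha,\beta)$. Hence $p=(\lambda-\alpha)(\lambda-\gamma)(\lambda-\delta)$ with $\delta\ge\beta$, and $\delta=\beta$ if $\beta<\ell$. Thus $g=g_m$, and \eqref{whitham} holds.

If $O=\emptyset$, the same argument shows that $\lambda\sqrt{\lambda(\lambda-2a)}\,\partial_\lambda g$ is a polynomial.

\textbf{Step 5. Uniqueness.} Call a continuous function on $\C\setminus\{0\}$ \emph{$\ell$-admissible} if:
\begin{itemize}
\item it is harmonic off $[0,2a]$, and equals $\frac12(\zeta-\Re\lambda)+O(\lambda^{-1})$ at infinity;
\item it equals $c\Re(-\lambda)^{-1/2}+O(1)$ at zero, for some real $c$;
\item it vanishes on $[\ell,2a]\setminus\{0\}$ and is nonnegative on $(0,\ell)$;
\item it is superharmonic near $(0,\ell)$, and harmonic near the points of $(0,\ell)$ where it is positive.
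\end{itemize}
By Steps 2 and 4, $G$ is $\ell$-admissible. The signs found in Step 4 show that $\Re g_m$ is $\ell$-admissible for every solution of \eqref{whitham}.

Let $G_1,G_2$ be $\ell$-admissible, with $c_1\le c_2$. Then $(G_1-G_2)_+$ is subharmonic and bounded in $\C\setminus\{0\}$ and vanishes at infinity. So $G_1\le G_2$. The difference is harmonic at infinity and zero there, so $G_1=G_2$ by the maximum principle.

If $O=\emptyset$, then $G$ and $\Re g_l$ are both $0$-admissible, so $g=g_l$. This settles the case $\ell=0$. Let $\ell>0$. Since $\Im\kappa_a'(\mu+i0)<0$ on $(0,2a)$, the function $\Re g_l$ is $\ell$-admissible exactly when $\zeta\le\zeta_0$. Hence $O=\emptyset$ if and only if $\zeta\le\zeta_0$. For $\zeta>\zeta_0$, Step 4 provides a solution of \eqref{whitham}, and it is unique.

Finally, $O$ grows with $\zeta$ because $G$ does. By Step 1, $G\to-\Re\bar M>0$ on $(0,\ell)$ as $\zeta\uparrow s$.
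\end{proof}

Put $E(\zeta)=[0,\alpha]\cup[\beta,2a]$ when $g=g_m$, and $E(\zeta)=[0,2a]$ when $g=g_l$.

\begin{lem}\label{local}
For almost all $\zeta<s$, the derivative $\kappa=\partial_\zeta g$ exists, $\Re\kappa$ extends harmonically to $\C\setminus E(\zeta)$, and $\Re\kappa$ vanishes continuously on the interior of $E(\zeta)$.
\end{lem}

\begin{proof}
Take $\zeta\ne\zeta_0$ at which $g$ is differentiable and, if $g=g_m$, at which $\alpha$ and $\beta$ are continuous. For $\varepsilon>0$ the quotients $(G(\cdot,\zeta+\varepsilon)-G(\cdot,\zeta))/\varepsilon$ are harmonic off $E(\zeta)$ and vanish on $E(\zeta+\varepsilon)\setminus\{0\}$. By Step 1 above, they are locally uniformly bounded in $\C\setminus\{0\}$. Let $\varepsilon\to0$, using odd reflection across the interior of $E(\zeta)$.
\end{proof}

\section{Model problems}\label{S5}

Both model problems reduce to the next lemma. To allow for weak limits, we consider \eqref{X} with $u=v$ and with $u_x^2\dd x$ replaced by a measure $\varrho\ge v'^2\dd x$.

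\begin{lem}\label{product}
Let $c,q,e$ be real constants and $h=v-c$. Suppose that for each nonreal $\lambda$ this system has two solutions with
\[
\psi\tilde\psi=1+\frac h\lambda,\qquad(\varphi\tilde\psi-\psi\tilde\varphi)^2=(\lambda-c)^2-q-\frac e\lambda .
\]
Then $\varphi\tilde\psi+\psi\tilde\varphi=-hv'/\lambda$ almost everywhere, and, as measures,
\begin{equation}\label{tw1}
(hv')'=vh+\tfrac12(v^2-q)+\tfrac12\varrho,\qquad h\varrho=e+h(v^2-q).
\end{equation}
On the set $h\ne0$ the function $v$ is smooth, $\varrho=v'^2\dd x$, and
\begin{equation}\label{tw2}
v'^2=v^2-q+\frac eh,\qquad v''=v-\frac e{2h^2}.
\end{equation}
\end{lem}

\begin{proof}
The products $F_0=\psi\tilde\psi$, $F_1=\varphi\tilde\psi+\psi\tilde\varphi$ and $F_2=\varphi\tilde\varphi$ satisfy
\begin{equation}\label{FF}
\lambda F_0'=F_1+v'F_0,\qquad F_1'=\Bigl(\frac\lambda2-v\Bigr)F_0+\frac{2F_2}\lambda-\frac{F_0\,\varrho}{2\lambda},
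\end{equation}
and $F_1^2-4F_0F_2$ is the squared Wronskian. The first equation gives $F_1$, and the Wronskian then gives $F_2$. The second equation becomes
\[
\frac{(hv')'}\lambda=\frac{vh}\lambda+\frac{v^2-q-e\lambda^{-1}-h^2v'^2\lambda^{-2}}{2(\lambda+h)}+\Bigl(1+\frac h\lambda\Bigr)\frac\varrho{2\lambda}.
\]
The coefficients of $\lambda^{-1}$ and $\lambda^{-2}$ at infinity give \eqref{tw1}. That of $\lambda^{-3}$ gives $h^2v'^2=eh+h^2(v^2-q)$. The remaining claims follow from these three identities.
\end{proof}

\subsection{Elliptic and constant model problems}

For $0<\alpha<\beta<2a$, let $\mathcal W_{\alpha,\beta}$ be the set of translates of the periodic wave
\begin{equation}\label{wave}
v=a+\frac{\alpha+\beta}2-\nu,\qquad \nu'^2=\frac{(\nu-\alpha)(\beta-\nu)(2a-\nu)}\nu ,
\end{equation}
where $\nu$ is the smooth solution that oscillates between $\alpha$ and $\beta$. The proof of the next lemma follows Kotani \cite{Ko}.

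\begin{lem}\label{kotani}
Let $v$ be a random function with a translation invariant law, such that $v-v''\ge0$ and $\|v\|_*\le C$. Let $E$ be $[0,2a]$ or $[0,\alpha]\cup[\beta,2a]$, and let $\kappa=\E k_-$. Suppose that $\Re\kappa$ is harmonic off $E$ and vanishes continuously on the interior of $E$. Then almost surely $v\equiv a$ in the first case, and $v\in\mathcal W_{\alpha,\beta}$ in the second.
\end{lem}

\begin{proof}
Put $z_-=\lambda k_-=M_-+\frac12v'$ and $z_+=-\lambda k_+=M_+-\frac12v'$. These are Herglotz functions of $\lambda$, and so are
\[
S=z_-+z_+,\qquad H_0=-1/S,\qquad H_1=z_-z_+/S .
\]
A dot denotes $\partial_\lambda$. System \eqref{X} gives $M_\mp'=\pm(\frac14\lambda-\frac12v-\lambda k_\mp^2)$, and hence
\[
(\log S)'=-(k_-+k_+),\qquad
\Bigl(\frac{\dot M_--\dot M_+}S\Bigr)'=\frac{k_-^2+k_+^2+\frac12}S-\frac{\dot S}\lambda .
\]
The derivative of a bounded stationary function has mean zero. The first identity thus gives $\E k_+=-\kappa$ and $\E S=2\lambda\kappa$. The second then gives
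\begin{equation}\label{kdot}
-\dot\kappa=\tfrac14\E H_0+\lambda^{-2}\E H_1 .
\end{equation}
Now let $\lambda=\mu+i\varepsilon$ with $\varepsilon>0$. The same reasoning for $\log(I/|\psi|^2)$, together with Lemma \ref{weyl}(b), gives for either sign
\begin{equation}\label{lyap}
\frac{2\Re\kappa}\varepsilon=\E\Bigl[\frac1{4\Im z_\pm}+\frac1{|\lambda|^2\Im(-1/z_\pm)}\Bigr].
\end{equation}
For any $z_\pm$ in the upper half-plane,
\[
\Theta:=\frac1{\Im z_-}+\frac1{\Im z_+}-4\Im\frac{-1}{z_-+z_+}
=\Bigl(\frac1{\Im z_-}+\frac1{\Im z_+}\Bigr)\frac{|z_-+\bar z_+|^2}{|z_-+z_+|^2}\ge0 .
\]
Add the two identities \eqref{lyap}, and apply the last formula to $z_\pm$ and to $-1/z_\pm$. With \eqref{kdot}, we obtain
\[
\tfrac1{16}\E\Theta\le\frac{\Re\kappa}\varepsilon+\Im\dot\kappa+\Im\bigl((\lambda^{-2}-|\lambda|^{-2})\E H_1\bigr).
\]
Let $\varepsilon\to0$, with $\mu$ in the interior of $E$. The sum of the first two terms tends to zero, by reflection and the Cauchy--Riemann equations. The third tends to zero for almost all $\mu$, because $\E H_1$ is a Herglotz function. By Fatou's lemma and Fubini's theorem, almost surely $z_-+\bar z_+=0$, and so $\Re S=0$, almost everywhere on $E$.

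On $\R\setminus E$ the function $\dot\kappa$ is real and analytic. By \eqref{kdot}, the measure of $\E H_0$ vanishes there, and hence almost surely so does that of $H_0$. Thus $H_0$ is real and increasing on each component of $\R\setminus E$, and $H_0\sim-1/\lambda$ at infinity. It follows that $S<0$ on $(-\infty,0)$ and $S>0$ on $(2a,\infty)$. If there is a gap, then $S>0$ on $(\alpha,\nu)$ and $S<0$ on $(\nu,\beta)$, for some $\nu\in[\alpha,\beta]$.

A Herglotz function is determined by its boundary argument up to a positive factor. In the two cases we therefore have
\[
S=\sqrt{\lambda(\lambda-2a)}\qquad\text{and}\qquad S=\frac{\sqrt{R(\lambda)}}{\lambda-\nu}.
\]
By stationarity and continuity, almost surely this holds at every $x$. Compare with $S=\lambda-v+O(\lambda^{-1})$. In the first case $v\equiv a$. In the second, $v=c-\nu$ with $c=a+\frac12(\alpha+\beta)$.

In the second case, normalize the two Weyl solutions to have Wronskian $\sqrt R/\lambda$. Their product is $1-\nu/\lambda$, so Lemma \ref{product} applies with $h=-\nu\ne0$. The first equation in \eqref{tw2} is \eqref{wave}. The second excludes the constants $\nu\equiv\alpha$ and $\nu\equiv\beta$, since these roots are simple.
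\end{proof}

\subsection{Model problem at the front}

\begin{lem}\label{inverse}
Let $\|u_n\|_*$ be bounded. Suppose that the functions $M_-(0;\cdot)$ of $u_n$ converge to \eqref{Mbar}, with $s_-=s<2a$ and $s\ne a$. Then $u_n\to v$ in $H^1(-L,0)$ for every $L$, where $v$ is as follows.
\begin{enumerate}
\item[(a)] If $s>a$, let $x_0>0$ satisfy $\cosh x_0=s/(2a-s)$. Then $v$ has period $2x_0$, and $v=(2a-s)\cosh(x+x_0)$ on $[-2x_0,0]$.
\item[(b)] If $s<a$, then $v$ decreases strictly from $a$ at $-\infty$ to $s$ at $0$, and
\[
v'^2=\frac{(v-a)^2(v-s+2a)}{v-s}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Along a subsequence, $u_n\to v$ locally uniformly, and $u_n'^2\dd x\to\varrho$ weakly as measures on $(-\infty,0]$. By \eqref{herg}, $v(0)=s$. By the theorems of Helly and Montel, we may assume that the fundamental solutions of \eqref{X}, normalized at $0$, converge to solutions of the limiting system. If $\varrho$ has an atom at $0$, the initial data are understood to the right of it.

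Let $\Psi$ and $\tilde\Psi$ be the limiting solutions with data $(1,\bar M)^{\mathsf T}$ and $(1,-\bar M)^{\mathsf T}$. The products $F_0,F_1,F_2$ depend on $\bar M$ only through $\bar M^2$. Hence they are holomorphic in $\C\setminus\{0\}$.

Let $\Im\lambda>0$ and $x<0$. The ratio $\varphi/\psi$ is a limit of Weyl functions, so it has the form \eqref{herg}. Also $\Im(\tilde\varphi/\tilde\psi)<0$, because $\Im(\tilde\varphi\overline{\tilde\psi})$ increases with $x$ and is negative at $0$. The Wronskian identity reads
\[
F_0\Bigl(\frac\varphi\psi-\frac{\tilde\varphi}{\tilde\psi}\Bigr)=2\bar M,\qquad\text{so}\qquad|F_0|\le\frac{4|\bar M|}{|\Im\lambda|}.
\]
By \eqref{laurent}, $F_0=c_0(x)+c_1(x)/\lambda$. Moreover,
\[
F_1=2F_0\frac\varphi\psi-2\bar M=(c_0-1)\lambda+c_1-vc_0+s+O(\lambda^{-1}).
\]
The first equation in \eqref{FF} now gives $c_0'=c_0-1$ and $c_1'-v'c_0=c_1-vc_0+s$. Since $c_0(0)=1$ and $c_1(0)=0$, we find $c_0=1$ and $c_1=v-s$. So Lemma \ref{product} applies with $c=s$ and with $q,e$ from \eqref{Mbar2}. Each component of $\{v\ne s\}$ has a finite right endpoint, at which $v=s$.

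In case (a), $e=0$ and $0<q=(2a-s)^2<s^2$. On a component, $v''=v$ and $v'^2=v^2-q$. If $v>s$ there, then $v$ is unbounded, which is impossible. So each component carries one full arc of $\sqrt q\cosh$, of length $2x_0$. By the first identity in \eqref{tw1}, $v$ cannot equal $s$ on an interval. Hence the arcs are adjacent, and $v$ is as stated.

In case (b), $e>0$, so $\{v=s\}$ has measure zero by the second identity in \eqref{tw1}. The first equation in \eqref{tw2} is the one in the statement. Near the right endpoint of a component it forces $v>s$. Then $v$ rises monotonically to $a$ as $x\to-\infty$. So the only component is $(-\infty,0)$.

In both cases $F_1=-hv'/\lambda$ tends to zero at each zero of $h$, and its initial value is zero. By \eqref{FF}, $\varrho$ has no atoms at these points. Hence $\varrho=v'^2\dd x$, and the convergence is strong. The limit does not depend on the subsequence.
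\end{proof}

\section{Asymptotics}\label{S6}

Throughout this section Assumptions 1 and 2 hold, $a\ge|b|$, and $\theta,s$ are given by \eqref{speed}. The front is the characteristic $X(t)=X_+(t)$, and $D(t)$ is the energy \eqref{D} lost up to time $t$.

\begin{teor}\label{T1}\textbf{Speed of the front and rate of dissipation.} As $t\to\infty$,
\[
\frac{X(t)}t\to s,\qquad\frac{D(t)}t\to8\theta^2(1-\theta)^2(a-b)^3 .
\]
\end{teor}

\begin{proof}
We apply Lemma \ref{match}. Since $f_a(0)\ge f_{|b|}(0)$, the root $s$ in that lemma is nonnegative, and its equation is $f_a(s)=3b^2-2bs$.

If $a\le3|b|$, the root is $s=\frac32(a+b)\le a$. The loss rate is
\[
2a(a-s)^2+2|b|(s-b)^2=\tfrac12(a-b)^3 .
\]
If $a>3|b|$, then $b=-\theta^2(a-b)$. The number $s=b+2(1-\theta)(a-b)$ lies in $(a,2a)$ and satisfies
\[
(2a-s)^2=\theta^2(2-\theta)^2(a-b)^2=3b^2-2bs .
\]
The loss rate is $2|b|(s-b)^2$. In both cases these values agree with \eqref{speed} and \eqref{rate}.
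\end{proof}

In particular $\ell=2(a-b)(1-2\theta)$, which is positive exactly when $a>3|b|$.

\begin{teor}\label{T2}\textbf{Elliptic and constant asymptotics.} For $\zeta\ne s$, define the set $\mathcal W(\zeta)$ as follows.
\begin{enumerate}
\item If $\zeta>s$, it consists of the constant $b$.
\item If $a>3|b|$ and $\zeta_0<\zeta<s$, it is the set $\mathcal W_{\alpha,\beta}$ of waves \eqref{wave}, with $\alpha(\zeta),\beta(\zeta)$ taken from the unique solution of \eqref{whitham}.
\item For all other $\zeta<s$, it consists of the constant $a$.
\end{enumerate}
Then, for all $L,N>0$,
\[
\lim_{t\to\infty}\frac1t\int_{|x|\le Nt}\ \inf_{v\in\mathcal W(x/t)}\|u(x+\cdot,t)-v\|_{H^1(-L,L)}\dd x=0 .
\]
\end{teor}

\begin{proof}
The integrand is bounded. The region $\zeta>s$ is the left region of the reflected solution, for which $\ell=0$. So it suffices to treat $\zeta_1t\le x\le\zeta_2t$ with $\zeta_2<s$.

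Choose $x$ uniformly in this interval, and consider the law of $(x/t,\,u(x+\cdot,t))$ in $\R\times H^1_{\rm loc}$. On any fixed compact set, these translates have $m\ge0$ for large $t$. Their derivatives are therefore bounded in $BV$ there, and the laws are tight along any sequence $t\to\infty$.

In a limit law, $\zeta$ is uniformly distributed. The conditional law of the second component $v$ is translation invariant for almost all $\zeta$, and it is carried by functions with $v-v''\ge0$ and $\|v\|_*\le C$. Write $\E_\zeta$ for the conditional expectation. The functional $\int_0^1k_-\dd x$ is bounded and continuous, so Lemma \ref{phase} gives
\[
\int_{\zeta'}^{\zeta''}\E_\zeta k_-\dd\zeta=g(\lambda,\zeta'')-g(\lambda,\zeta') .
\]
Thus $\E_\zeta k_-=\partial_\zeta g$ for almost all $\zeta$. By Lemmas \ref{local} and \ref{kotani}, $v\in\mathcal W(\zeta)$ almost surely.

The distance from $v$ to $\mathcal W(\zeta)$ is continuous in $(\zeta,v)$ except at countably many values of $\zeta$. Its mean therefore tends to zero.
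\end{proof}

\begin{teor}\label{T3}\textbf{The breaking front.} Let $a>3|b|$, and let $x_0>0$ satisfy $\cosh x_0=s/(2a-s)$. For $x\le0$, let $v_*$ be the function of period $2x_0$ with
\[
v_*(x)=(2a-s)\cosh(x+x_0),\qquad-2x_0\le x\le0 .
\]
For $x\ge0$, define $v_*(x)\in(b,s]$ by
\[
x=\int_{v_*(x)}^s\sqrt{\frac{s-v}{s-2b-v}}\;\frac{\mathrm dv}{v-b}.
\]
Then, for every $L>0$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\|u(X(t)+\cdot,t)-v_*\|_{H^1(-L,L)}\dd t=0 .
\]
\end{teor}

\begin{proof}
Here $s>a$. By Lemmas \ref{behind} and \ref{inverse}(a), $u(X(t)+\cdot,t)\to v_*$ in $H^1(-L,0)$ outside a set of times of density zero. The reflected solution has left limit $|b|$ and front speed $-s<|b|$. Lemmas \ref{steady} and \ref{inverse}(b), applied to it, give the same convergence in $H^1(0,L)$. The norms are bounded by Lemma \ref{apriori}, and the claim follows.
\end{proof}

\begin{com}
The two descriptions match. As $\zeta\uparrow s$ we have $(\alpha,\beta)\to(0,\ell)$. The speed $a+\frac12(\alpha+\beta)$ of the wave \eqref{wave} then tends to $s$, and its equation becomes $v'^2=v^2-(2a-s)^2$, which is that of the peakon train. Since $\alpha>0$ for every $\zeta<s$, the waves are smooth on each ray behind the front and become peaked only in this limit.
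\end{com}

\end{document}
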